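\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{oldtheorem}{Theorem A}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\small

\title{\bf The cone-volume measure and the fluctuations of random Lipschitz functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize In 1975, Brascamp, Lieb and Lebowitz asked for the size of the fluctuations of a uniformly random real Lipschitz function on $\Z^d$. We show that its variance is bounded for $d\geq 3$ and logarithmic for $d=2$. In fact, on every graph of bounded degree and for every even convex potential, the covariance of the random surface is comparable to the Green function. For $d\geq3$, the maximum of the Lipschitz function in a box of side $L$ has order $(\log L)^{1/d}$. The proofs rest on the log-Minkowski inequality, in the recent non-symmetric form of Liu, Sun and Xiong. We deduce from it that the cone-volume measure of a convex body bounds its covariance from above. In particular, $\Gamma_2K\subseteq\sqrt n\,\Gamma_{-2}K$ for every centered convex body $K$ in $\R^n$, with equality for simplices.
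\end{abstract}

\section{Introduction}

Let $K$ be a convex body in $\R^n$ with the origin in its interior. We write $V(K)$, $h_K$ and $S_K$ for its volume, support function and surface area measure, and $\nu(x)$ for the outer unit normal at $x\in\partial K$. The body is called centered if its centroid is the origin, and symmetric if $K=-K$. Up to the factor $1/n$, the measure $h_KdS_K$ is the cone-volume measure of $K$.

B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} conjectured that symmetric convex bodies satisfy the log-Minkowski inequality
$$\frac1{V(K)}\int_{S^{n-1}}\log\frac{h_L}{h_K}\ h_K\,dS_K\geq\log\frac{V(L)}{V(K)}\ ,$$
an equivalent form of their log-Brunn-Minkowski inequality, and they proved it in the plane. Saroglou \cite{Sar} treated unconditional bodies and showed that the conjecture amounts to the (B)-property of the cube in all dimensions. A proof of the conjecture appeared recently in the preprint \cite{OA1}. Liu, Sun and Xiong extended the method to bodies without symmetry. Set
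$$\Psi(K)=\min_{\xi\in\R^n}\int_Ke^{-\xi\cdot x}dx\ .$$
The minimum is attained at the unique vector $\xi_K$ for which $\int_Kxe^{-\xi_K\cdot x}dx=0$. The following is the limit $p\to0$ of Theorem 1.5 of their preprint \cite{LSX}.

\begin{oldtheorem}
If $K$, $L$ are convex bodies containing the origin in their interiors, then
$$\frac1{\Psi(K)}\int_{\partial K}\log\frac{h_L(\nu(x))}{h_K(\nu(x))}\ h_K(\nu(x))\,e^{-\xi_K\cdot x}\,d\mathcal H^{n-1}(x)\geq\log\frac{\Psi(L)}{\Psi(K)}\ .$$
\end{oldtheorem}

It follows that the cone-volume measure determines a centered body up to dilations of its direct summands \cite{LSX}. Our aim is to show that it also controls how the mass of the body is distributed, with no loss in the dimension. This settles an old problem about a family of sections of the cube, which we now describe.

Let $G=(X,E)$ be a finite connected simple graph and let $X_0$ be a non-empty proper subset of $X$. Identify the functions $\varphi:X\to\R$ that vanish on $X_0$ with $\R^n$, where $n=|X\setminus X_0|$. Orient the edges arbitrarily and write $\nabla_e\varphi$ for the increment of $\varphi$ along $e$. The Dirichlet energy
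$$D(v)=\sum_{e\in E}(\nabla_ev)^2$$
is a positive definite quadratic form. The inverse of its matrix is the Green function $\G$, and $\G(x,x)$ is the effective resistance between $x$ and $X_0$.

By a \emph{potential} we mean an even, convex, lower semicontinuous function $U:\R\to[0,\infty]$ with $U(0)=0$ and $0<\int e^{-U}<\infty$. Its scale is $\ell(U)=\sup\{s\ |\ U(s)\leq1\}$. The \emph{random surface} with potential $U$ is the random function $\varphi$ whose density is proportional to
$$\exp\Big(-\sum_{e\in E}U(\nabla_e\varphi)\Big)\ .$$
The \emph{hammock potential} equals $0$ on $[-1,1]$ and $\infty$ elsewhere. In that case $\varphi$ is uniformly distributed on the polytope of 1-Lipschitz functions, which is linearly equivalent to a central section of the cube $[-1,1]^E$.

\begin{problem}[Brascamp, Lieb and Lebowitz \cite{BLL}]\label{problem}
Consider the random surface in a box of side $L$ in $\Z^d$. Is the variance of its height bounded for $d\geq3$, and of order $\log L$ for $d=2$? In particular, is this so for the hammock potential?
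\end{problem}

When $U''$ is bounded away from zero, the upper bounds follow from the Brascamp-Lieb inequality \cite{BLL}. Magazinov and Peled \cite{MaP} obtained them on tori when $U''>0$ almost everywhere. Dario \cite{Da} allowed $U$ to be flat on a bounded set, provided that $U''$ grows like a power. Sellke \cite{Se} proved localization on transient graphs for potentials, not necessarily convex, with $U'(s)\geq\min\{\varepsilon s,(1+\varepsilon)/s\}$ for $s>0$. For the hammock potential, the logarithmic lower bound in the plane is due to Mi\l o\'s and Peled \cite{MiP}; see also Cohen-Alloro and Peled \cite{CP}. None of the upper bounds just quoted covers this potential, and we are not aware of an earlier proof that its variance is bounded in any dimension $d\geq3$.

Our main result answers Problem \ref{problem} for all even convex potentials at once.

\begin{theorem}\label{main}
For every $\Delta\geq2$ there are $c,C>0$, depending only on $\Delta$, such that the following holds. If $G$ has maximal degree at most $\Delta$ and $U$ is any potential, then
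$$c\,\ell(U)^2\,\G\ \leq\ \Cov(\varphi)\ \leq\ C\,\ell(U)^2\,\G$$
in the sense of quadratic forms.
\end{theorem}

Thus, on an infinite connected graph of bounded degree, the variance at a vertex stays bounded as the boundary recedes if and only if the graph is transient. For Lipschitz functions, the comparison with the Gaussian free field extends to large deviations.

\begin{theorem}\label{hammock}
Let $G$ have maximal degree at most $\Delta$ and let $U$ be the hammock potential. With $c,C>0$ depending only on $\Delta$, the following are true:\\
(i) For every convex Borel set $A\subseteq\R^n$,
$$\Prob(\varphi\in A)\leq\exp\big(-c\inf\{D(v)\ |\ v\in A,\ v\textnormal{ is 1-Lipschitz}\}\big)\ .$$
(ii) For every $\theta\in\R^n$, we have $\E e^{\theta\cdot\varphi}\leq\exp(C\,\theta\cdot\G\theta)$. If $G$ is edge-transitive and $X_0$ is a single vertex, one may take $C=|E|/(2n)$.
\end{theorem}

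\begin{corollary}\label{lattice}
Let $X=\{-L,\dots,L\}^d$ and $X_0=\{x\in X\ |\ \|x\|_\infty=L\}$, where $L\geq2$. With constants depending only on $d$:\\
I. For every potential, $\ell(U)^{-2}\,\E\varphi(0)^2$ has order $\log L$ if $d=2$, and order $1$ if $d\geq3$.\\
II. For the hammock potential and $d=2$, we have $\max|\varphi|\leq C\log L$ with probability tending to 1 as $L\to\infty$.\\
III. For the hammock potential and $d\geq3$, we have $\Prob(\varphi(x)\geq t)\leq e^{-ct^d}$ for all $x\in X$ and $t\geq1$. Moreover, with probability tending to 1,
$$c(\log L)^{1/d}\leq\max|\varphi|\leq C(\log L)^{1/d}\ .$$
\end{corollary}

To state the geometric inequality behind these results, define
$$Q_K(v)=\frac1{V(K)}\int_{S^{n-1}}\Big(\frac{v\cdot u}{h_K(u)}\Big)^2h_K(u)\,dS_K(u)\ .$$
The ellipsoid $\Gamma_{-2}K=\{Q_K\leq1\}$ was introduced by Lutwak, Yang and Zhang \cite{LYZ1}. The Legendre ellipsoid $\Gamma_2K$ is given by $h_{\Gamma_2K}(\theta)^2=\frac{n+2}{V(K)}\int_K(\theta\cdot x)^2dx$. The Cram\'er-Rao inequality of \cite{LYZ2} asserts that $\Gamma_{-2}K\subseteq\Gamma_2K$. Part (ii) below is its sharp reverse.

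\begin{theorem}\label{geometric}
Let $K$ be a centered convex body in $\R^n$.\\
(i) If $A\subseteq K$ is a Borel set of positive volume with centroid $v$, then
$$\log\frac{V(A)}{V(K)}\leq\frac1{V(K)}\int_{S^{n-1}}\log\Big(1-\frac{v\cdot u}{h_K(u)}\Big)h_K(u)\,dS_K(u)\ .$$
(ii) $\Gamma_2K\subseteq\sqrt n\ \Gamma_{-2}K$, with equality if $K$ is a simplex.\\
(iii) If $K$ is symmetric, then $\frac1{V(K)}\int_Ke^{\theta\cdot x}dx\leq\exp\big(\frac12h_{\Gamma_{-2}K}(\theta)^2\big)$ for all $\theta\in\R^n$.
\end{theorem}

Theorem \ref{geometric} is a short deduction from Theorem A, applied to two \emph{translates of one body}. For this reason the non-symmetric inequality is needed even when $K$ is symmetric. The link with Problem \ref{problem} is that, for the Lipschitz polytope, $Q_K$ is a Dirichlet energy whose conductances are the cone volumes of the facets. These can be estimated one edge at a time.

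\begin{remark}
By the preprint \cite{OA2}, a centered log-concave measure whose linear functionals are subgaussian with parameter $a$ satisfies a logarithmic Sobolev inequality with constant $Ca^2$. Together with Theorem \ref{hammock} (ii), this gives $\operatorname{Ent}(f^2)\leq C(\Delta)\,\E(\nabla f\cdot\G\nabla f)$ for smooth functions $f$ of a random Lipschitz function. We make no use of this below.
\end{remark}

In Section 2 we derive Corollary \ref{lattice} from the main theorems. Section 3 contains the proof of Theorem \ref{geometric}. The upper bound in Theorem \ref{main}, together with Theorem \ref{hammock}, is proved in Section 4, and the lower bound in Section 5.

\section{Heights on the integer lattice}

We begin with the consequences for $\Z^d$, taking Theorems \ref{main} and \ref{hammock} for granted.

\medskip
\noindent Proof of Corollary \ref{lattice}:

It is classical that $\G(0,0)$ and $\max_x\G(x,x)$ have order $\log L$ for $d=2$ and order 1 for $d\geq3$. So I follows from Theorem \ref{main}. For $d=2$, Theorem \ref{hammock} (ii) gives $\Prob(\varphi(x)\geq t)\leq\exp(-ct^2/\log L)$, and II follows by a union bound.

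Let $d\geq3$ and $t\geq1$. Suppose that $v$ is 1-Lipschitz, vanishes on $X_0$ and satisfies $v(x)\geq t$. Extend it by zero to $\Z^d$. Then $v\geq t/2$ at $ct^d$ points at least, so the Sobolev inequality on $\Z^d$ yields
$$D(v)\geq c\Big(\sum_y|v(y)|^{\frac{2d}{d-2}}\Big)^{\frac{d-2}d}\geq c't^d\ .$$
Theorem \ref{hammock} (i) now gives the tail estimate in III, and a union bound gives the upper bound for the maximum.

For the lower bound, let $L$ be large and put $t=\lfloor\frac18(\log_3L)^{1/d}\rfloor$. We can choose $L^2$ points $x_j\in8t\Z^d$ such that the sets $W_j=\{x\ |\ \|x-x_j\|_1<4t\}$ lie in $X\setminus X_0$. These sets are disjoint, no edge joins two of them, and $3^{|W_j|}\leq L$. Condition on the values of $\varphi$ outside $\bigcup_jW_j$, and suppose that these values lie in $[-t,t]$. The restrictions of $\varphi$ to the sets $W_j$ are then independent and, almost surely, uniform on full-dimensional polytopes $P_j\subseteq\R^{W_j}$.

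The maximum of any element of $P_j$ and the function $3t-\|x-x_j\|_1$ is an element $\psi$ of $P_j$ with $\psi(x_j)\geq3t$. The homothety $f\mapsto(f+2\psi)/3$ sends $\{f\in P_j\ |\ |f(x_j)|\leq t\}$ into its complement in $P_j$. Hence this set has conditional probability at most $(1+3^{-|W_j|})^{-1}$. Consequently,
$$\Prob(\max|\varphi|\leq t)\leq(1+1/L)^{-L^2}\longrightarrow0\ .\ \ \Box$$

\section{Reduction to the log-Minkowski inequality}

We will need Theorem \ref{geometric} for exponential densities on possibly unbounded sets. Let $C\subseteq\R^m$ be closed and convex, with non-empty interior, and let $\xi\in\R^m$ satisfy $Z=\int_Ce^{-\xi\cdot x}dx<\infty$. Define
$$d\mu=Z^{-1}e^{-\xi\cdot x}dx\ \textnormal{ on }C\ ,\qquad d\mu_\partial=Z^{-1}e^{-\xi\cdot x}d\mathcal H^{m-1}\ \textnormal{ on }\partial C\ .$$
Let $b$ be the barycenter of $\mu$, and put $g(x)=(x-b)\cdot\nu(x)>0$ for almost every $x\in\partial C$. Finally, set
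$$\Theta(t)=-t-\log(1-t)\geq0\ ,\qquad t<1\ .$$

\begin{lemma}\label{barrier}
(a) If $\mu(A)>0$ and the restriction of $\mu$ to $A$ has barycenter $b+v$, then
$$\log\frac1{\mu(A)}\geq\int_{\partial C}g\,\Theta\Big(\frac{v\cdot\nu}g\Big)d\mu_\partial\ .$$
(b) For every $v\in\R^m$,
$$v\cdot\Cov(\mu)^{-1}v\geq\int_{\partial C}\frac{(v\cdot\nu)^2}g\,d\mu_\partial\ .$$
\end{lemma}
Proof. Assume first that $C$ is bounded. Consider the Cram\'er transform
$$I(v)=\sup_\theta\{\theta\cdot v-\Phi(\theta)\}\ ,\qquad\Phi(\theta)=\log\int e^{\theta\cdot(x-b)}d\mu(x)\ .$$
Let $b+v\in\operatorname{int}C$, and set $K=C-b$ and $L=K-v$. Since $b$ is the barycenter of $\mu$, we have $\xi_K=\xi$. For every $\theta$,
$$\int_Le^{-(\xi-\theta)\cdot x}dx=\Psi(K)\exp\big(\xi\cdot v-\theta\cdot v+\Phi(\theta)\big)\ ,$$
and therefore $\log(\Psi(L)/\Psi(K))=\xi\cdot v-I(v)$. Also $h_K(\nu)=g$ and $h_L(\nu)=g-v\cdot\nu$, while the divergence theorem gives $\int\nu\,d\mu_\partial=-\xi$. With these substitutions, Theorem A reads
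\begin{equation}\label{cramer}
I(v)\geq\int_{\partial C}g\,\Theta\Big(\frac{v\cdot\nu}g\Big)d\mu_\partial\ .
\end{equation}
In the situation of (a), the point $b+v$ lies in the interior of $C$. Jensen's inequality gives $e^{\Phi(\theta)}\geq\mu(A)e^{\theta\cdot v}$ for all $\theta$, that is, $I(v)\leq-\log\mu(A)$. This proves (a). Since $I(v)=\frac12v\cdot\Cov(\mu)^{-1}v+o(|v|^2)$ and $\Theta(t)=t^2/2+O(t^3)$, we obtain (b) by expanding (\ref{cramer}) at $v=0$.

If $C$ is unbounded, apply the above to its intersection with the ball of radius $T$ about the origin. The integrands are non-negative, so the part of the boundary lying on the sphere may be discarded. As $T\to\infty$, the masses, barycenters and covariances converge, because a log-concave probability measure has finite moments. Fatou's lemma finishes the proof. $\Box$

\medskip
\noindent Proof of Theorem \ref{geometric}:

Part (i) is Lemma \ref{barrier} (a) with $C=K$ and $\xi=0$, since $\int u\,dS_K(u)=0$.

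If $K$ is symmetric, then $S_K$ is even. As $\Theta(t)+\Theta(-t)=-\log(1-t^2)\geq t^2$, inequality (\ref{cramer}) gives $I\geq Q_K/2$ in the interior of $K$. Taking $v=\nabla\Phi(\theta)\in\operatorname{int}K$, we get
$$\Phi(\theta)=\theta\cdot v-I(v)\leq\theta\cdot v-\tfrac12Q_K(v)\leq\tfrac12h_{\Gamma_{-2}K}(\theta)^2\ ,$$
which is (iii).

For (ii), let $\Sigma$ be the covariance matrix of the uniform measure on $K$. Take
$$C=\{(x,t)\in\R^n\times[0,\infty)\ |\ x\in tK\}\ ,\qquad\xi=e_{n+1}\ .$$
Then $Z=n!\,V(K)$, and $\mu$ is the law of $(ty,t)$, where $y$ is uniform on $K$ and $t$ is independent of $y$ with density $t^ne^{-t}/n!$. Thus $b=(0,n+1)$, the components $x$ and $t$ are uncorrelated, and $\Cov(x)=(n+1)(n+2)\Sigma$.

Suppose that $y\in\partial K$ has outer unit normal $u$. Then $N=(u,-h_K(u))$ is normal to $C$ at $(ty,t)$. At this point $g=(n+1)h_K(u)/|N|$, and the surface element is $|N|\,t^{n-1}d\mathcal H^{n-1}(y)\,dt$. Lemma \ref{barrier} (b), applied to the vector $(v,0)$, becomes
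$$\frac{v\cdot\Sigma^{-1}v}{(n+1)(n+2)}\geq\frac{Q_K(v)}{n(n+1)}\ .$$
Since $\Gamma_2K=\{v\ |\ v\cdot\Sigma^{-1}v\leq n+2\}$, this is the required inclusion. For the regular simplex of inradius 1, we have $\Sigma=\frac n{n+2}\,\mathrm{Id}$ and $Q_K(v)=|v|^2$, so equality holds. Both ellipsoids commute with linear maps, so equality holds for every centered simplex. $\Box$

\section{The use of cone volumes as conductances}

We first make a reduction, which stays in force for the rest of the paper. Identify all the vertices of $X_0$ to a single root $o$ and delete the loops. Replace each family of $m$ parallel edges by one edge $e$, carrying the potential $U_e=mU$. Since $m\leq\Delta$, this changes $D$ and $\G$ by a factor of at most $\Delta$, and it does not change the law of $\varphi$. The new graph is simple, its vertices other than $o$ have degree at most $\Delta$, and no two of the linear functionals $\nabla_e$ are proportional.

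On such a graph, call a family of potentials $(U_e)_{e\in E}$ \emph{$\Lambda$-admissible} if, for all $e$,
$$U_e(1)\leq\Lambda\qquad\textnormal{and}\qquad U_e(s)\geq1\ \textnormal{ for }s>1\ .$$
By convexity, $U_e(s)\geq|s|$ whenever $|s|>1$. In this section $(U_e)$ is $\Lambda$-admissible, and $\varphi$ has density $Z^{-1}\exp(-\sum_eU_e(\nabla_e\varphi))$.

Regard $\nabla_e$ as a vector in $\R^n$. The density of $\nabla_e\varphi$ is $e^{-U_e}k_e$, where
$$k_e(s)=\frac1{Z|\nabla_e|}\int_{\{\nabla_e\varphi=s\}}\exp\Big(-\sum_{e'\neq e}U_{e'}(\nabla_{e'}\varphi)\Big)d\mathcal H^{n-1}(\varphi)\ .$$
By Pr\'ekopa's theorem, $k_e$ is log-concave. It is also even, so it is non-increasing on $[0,\infty)$.

Let $a_e=\sup\{s\ |\ U_e(s)<\infty\}$. If $a_e<\infty$, let $w_e=e^{-U_e(a_e)}k_e(a_e)$ be the density of $\nabla_e\varphi$ at the end of its range. If $a_e=\infty$, all terms containing $w_e$ are to be omitted. Let $\rho_e$ be the probability measure on $(0,\infty)$ with $\rho_e([s,\infty))=e^{-U_e(s)}$. It has density $U_e'e^{-U_e}$ on $(0,a_e)$ and, if $a_e<\infty$, mass $e^{-U_e(a_e)}$ at $a_e$.

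\begin{proposition}\label{edges}
(i) For every $v\in\R^n$,
$$v\cdot\Cov(\varphi)^{-1}v\geq2\sum_{e\in E}\Big(\int k_e\,d\rho_e\Big)^2(\nabla_ev)^2\ .$$
(ii) If $\Prob(\varphi\in A)>0$ and $v=\E(\varphi\ |\ \varphi\in A)$, then
$$\Prob(\varphi\in A)\leq\prod_{e:\ a_e<\infty}\Big(1-\frac{(\nabla_ev)^2}{a_e^2}\Big)^{a_ew_e}\ .$$
\end{proposition}
Proof. We apply Lemma \ref{barrier} to the set
$$C=\{(\varphi,y)\in\R^n\times\R^E\ |\ y_e\geq U_e(\nabla_e\varphi)\textnormal{ for all }e\}\ ,$$
with the density $Z^{-1}\exp(-\sum_ey_e)$. The first component has the law of the random surface. Write $s_e=\nabla_e\varphi$. The barycenter is $(0,\bar y)$, where $\bar y_e=1+\E U_e(s_e)$. The measure is invariant under $(\varphi,y)\mapsto(-\varphi,y)$, so $\varphi$ and $y$ are uncorrelated.

For each $e$, the boundary of $C$ contains two kinds of pieces.

The first is $C\cap\{y_e=U_e(s_e),\ |s_e|<a_e\}$. It has the outer normal $N=(U_e'(s_e)\nabla_e,-\mathbf 1_{\{e\}})$, and
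$$|N|\,g=g_e:=s_eU_e'(s_e)-U_e(s_e)+\bar y_e\ .$$
On this piece, the measure $|N|^{-1}d\mu_\partial$ projects onto the law of $\varphi$.

The second kind consists of the two faces $C\cap\{s_e=\pm a_e\}$, which may be empty. They have the outer normals $N=(\pm\nabla_e,0)$. On each of them $|N|\,g=a_e$, and the measure $|N|^{-1}d\mu_\partial$ has total mass $w_e$.

Different pieces have different normals, so they meet only at singular points of $\partial C$, which form a null set.

To prove (ii), use Lemma \ref{barrier} (a) for $A\times\R^E$ and keep only the faces of the second kind. With $t=\nabla_ev/a_e$, the two faces belonging to $e$ contribute
$$a_ew_e\big(\Theta(t)+\Theta(-t)\big)=-a_ew_e\log(1-t^2)\ .$$

To prove (i), use Lemma \ref{barrier} (b) for the vector $(v,0)$. It gives
$$v\cdot\Cov(\varphi)^{-1}v\geq\sum_ec_e(\nabla_ev)^2\ ,\qquad c_e=\E\frac{U_e'(s_e)^2}{g_e}+\frac{2w_e}{a_e}\ .$$
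By the Cauchy-Schwarz inequality,
$$c_e\,(\E g_e+2a_ew_e)\geq\big(\E|U_e'(s_e)|+2w_e\big)^2=4\Big(\int k_e\,d\rho_e\Big)^2\ .$$
On the other hand, the monotonicity of $k_e$ shows that
$$\E g_e+2a_ew_e=1+\int2rk_e(r)\,d\rho_e(r)\leq1+\int\!\!\int_{-r}^rk_e(s)\,ds\,d\rho_e(r)=1+\int_\R k_ee^{-U_e}ds=2\ .\ \ \Box$$

It remains to bound $k_e$ from below. This only involves a bounded neighborhood of $e$.

\begin{lemma}\label{local}
Let $F\subseteq E$ and $R=2|F|+2$. Then
$$\E\exp\Big(\frac12\sum_{e\in F}U_e(\nabla_e\varphi)\Big)\leq2^{|F|}\qquad\textnormal{and}\qquad\Prob\Big(\max_{e\in F}|\nabla_e\varphi|\leq\frac14\Big)\geq\frac12(4R)^{-|F|}\ .$$
\end{lemma}
Proof. The vector $s=(\nabla_e\varphi)_{e\in F}$ ranges over a subspace of dimension at most $|F|$. Its density there is $e^{-W}\kappa$, where $W(s)=\sum_{e\in F}U_e(s_e)$ and $\kappa$ is even and log-concave. Since $W(s)/2\geq W(s/2)$ and $\kappa(s)\leq\kappa(s/2)$,
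$$\E e^{W/2}\leq\int e^{-W(s)/2}\kappa(s)\,ds\leq\int e^{-W(s/2)}\kappa(s/2)\,ds\leq2^{|F|}\ .$$
By Markov's inequality, $W\leq R$ with probability at least $1/2$. On this event, $\max_e|s_e|\leq R$. The density of $s$ does not increase along rays from the origin, so contracting the event by the factor $4R$ gives the second assertion. $\Box$

\begin{lemma}\label{wall}
There is $c_0=c_0(\Delta,\Lambda)>0$ such that $k_e(1)\geq c_0$ for every $e\in E$.
\end{lemma}
Proof. There is a function $p$, vanishing at $o$, with $\nabla_ep=1$ and $|\nabla_{e'}p|\leq1/2$ for all $e'\neq e$. Indeed, if $e$ does not contain $o$, take $p=\pm1/2$ at its two endpoints and $p=0$ elsewhere. If $e$ goes from $o$ to $y$, take $p(y)=1$, $p=1/2$ at the neighbors of $y$ other than $o$, and $p=0$ elsewhere; for the opposite orientation, change the sign of $p$. In each case the set $F=\{e'\ |\ \nabla_{e'}p\neq0\}$ has at most $\Delta^2$ elements.

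Let $A=\{\varphi\ |\ \max_{e'\in F}|\nabla_{e'}\varphi|\leq1/4\}$ and fix $t\in[-1/4,1/4]$. The translation by $(1-t)p$ sends $A\cap\{\nabla_e\varphi=t\}$ into $\{\nabla_e\varphi=1\}$. It does not change the increments outside $F$. The new increments on $F\setminus\{e\}$ have absolute value at most $1/4+5/8<1$, so each of their potentials is at most $\Lambda$. Hence
$$k_e(1)\geq\frac{e^{-\Lambda|F|}}{Z|\nabla_e|}\int_{A\cap\{\nabla_e\varphi=t\}}\exp\Big(-\sum_{e'\in E}U_{e'}(\nabla_{e'}\varphi)\Big)d\mathcal H^{n-1}(\varphi)\ .$$
Integrating over $t$, we get $k_e(1)\geq2e^{-\Lambda|F|}\,\Prob(\varphi\in A)$, and Lemma \ref{local} applies. $\Box$

\medskip
\noindent Proof of the upper bound in Theorem \ref{main}:

By scaling, assume that $\ell(U)=1$. The family $(U_e)$ is then $\Delta$-admissible, and $\rho_e((0,1])\geq1/2$. So $\int k_e\,d\rho_e\geq k_e(1)/2\geq c_0/2$. Proposition \ref{edges} (i) yields
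$$v\cdot\Cov(\varphi)^{-1}v\geq\tfrac12c_0^2\,D(v)\ ,$$
which means that $\Cov(\varphi)\leq2c_0^{-2}\G$. $\Box$

\medskip
\noindent Proof of Theorem \ref{hammock}:

Here $a_e=1$ and $w_e=k_e(1)\geq c_0$. If $A$ is convex and has positive probability, then $v=\E(\varphi\ |\ \varphi\in A)$ belongs to $A$ and is 1-Lipschitz. So (i) follows from Proposition \ref{edges} (ii) and the inequality $1-t^2\leq e^{-t^2}$.

Let $K$ be the polytope of 1-Lipschitz functions. Its facet $\{\nabla_e\varphi=1\}$ lies at distance $1/|\nabla_e|$ from the origin and has area $w_e|\nabla_e|V(K)$. Therefore,
$$Q_K(v)=\sum_{e\in E}2w_e(\nabla_ev)^2\geq2c_0D(v)\qquad\textnormal{and}\qquad\sum_{e\in E}2w_e=n\ .$$
The first assertion of (ii) now follows from Theorem \ref{geometric} (iii).

If $X_0$ is a single vertex, the reduction made at the start of this section changes nothing, and we may identify $\R^n$ with the functions on $X$ modulo constants. The automorphisms of $G$ then act by linear maps that preserve $K$, and hence the cone volumes of its facets. In the edge-transitive case all the $w_e$ are therefore equal, so $Q_K=(n/|E|)D$. This gives the stated constant. $\Box$

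\section{Lower bounds}

The plan is to split each weight $e^{-U_e}$ into a smooth part and a remainder that is seldom chosen, and to shift the surface rigidly along the edges that carry the remainder. This idea goes back to Ioffe, Shlosman and Velenik \cite{ISV}. Versions for hard constraints appear in \cite{Ri}, \cite{MiP} and \cite{CP}. In the last two papers, nearly extremal edges are shown to be rare by reflection arguments. Here their rarity is a consequence of Proposition \ref{edges} (ii).

Set
$$\delta=\frac1{32\Delta}\ ,\qquad q=\Big(\frac\delta3\Big)^3\ ,\qquad\Lambda_0=2\log\frac2q\ ,\qquad\Lambda=\Delta\Lambda_0\ .$$
By scaling, assume that $\sup\{s\ |\ U(s)\leq\Lambda_0\}=1$. Then $\ell(U)\leq1$, so it suffices to prove that $\Cov(\varphi)\geq c(\Delta)\G$. The family $(U_e)$ is $\Lambda$-admissible, and $U_e(s)>\Lambda_0$ for $|s|>1$. Put $c_1=e^{-\Lambda}c_0(\Delta,\Lambda)$, and fix $\varepsilon=\varepsilon(\Delta)\in(0,q]$ with $2(2\varepsilon)^{c_1}\leq q$.

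On $[-1+\varepsilon/2,1-\varepsilon/2]$, each $U_e$ is Lipschitz with constant $2\Lambda/\varepsilon$. Mollify $e^{-U_e/2}$ at the scale $\varepsilon^2/(4\Lambda)$, and multiply the result by $e^{-\varepsilon/4}$ and by a smooth cutoff that equals 1 on $[-1+\varepsilon,1-\varepsilon]$ and is supported in $[-1+3\varepsilon/4,1-3\varepsilon/4]$. We obtain a smooth function $\zeta_e\geq0$, supported in $[-1,1]$, such that
\begin{equation}\label{zeta}
\zeta_e^2\leq e^{-U_e}\ \textnormal{ on }\R\ ,\qquad\zeta_e^2\geq(1-\varepsilon)e^{-U_e}\ \textnormal{ on }[-1+\varepsilon,1-\varepsilon]\ ,\qquad(\zeta_e')^2-\zeta_e\zeta_e''\leq Me^{-U_e}\ ,
\end{equation}
where $M$ depends only on $\Delta$. For the last inequality we used that $e^{-U_e}\geq e^{-\Lambda}$ on $[-1,1]$.

Given $\varphi$, declare the edges \emph{bad} independently, the edge $e$ with probability $1-(\zeta_e^2e^{U_e})(\nabla_e\varphi)$. Let $\B$ be the set of bad edges.

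\begin{lemma}\label{rare}
For every $F\subseteq E$, we have $\Prob(F\subseteq\B)\leq\delta^{|F|}$.
\end{lemma}
Proof. Let $F'\subseteq E$. We claim that each of the two events
$$A_1=\{|\nabla_e\varphi|>1\textnormal{ for all }e\in F'\}\ ,\qquad A_2=\{1-\varepsilon<|\nabla_e\varphi|\leq1\textnormal{ for all }e\in F'\}$$
has probability at most $q^{|F'|}$. For $A_1$, Lemma \ref{local} and Markov's inequality give the bound $(2e^{-\Lambda_0/2})^{|F'|}=q^{|F'|}$.

The probability of $A_2$ can only increase if we condition on $\max_{e\in F'}|\nabla_e\varphi|\leq1$. This amounts to setting $U_e=\infty$ outside $[-1,1]$ for $e\in F'$. The new family is still $\Lambda$-admissible, and for $e\in F'$ it has $a_e=1$ and $w_e\geq c_1$, by Lemma \ref{wall}. Split $A_2$ into $2^{|F'|}$ parts according to the signs of the increments on $F'$. On each part of positive probability, the conditional mean $v$ satisfies $|\nabla_ev|\geq1-\varepsilon$ for all $e\in F'$. By Proposition \ref{edges} (ii), that part has probability at most $(2\varepsilon)^{c_1|F'|}$. The claim follows from the choice of $\varepsilon$.

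By (\ref{zeta}),
$$\Prob(F\subseteq\B)\leq\E\prod_{e\in F}\Big(\varepsilon+\mathbf 1_{\{|\nabla_e\varphi|>1\}}+\mathbf 1_{\{1-\varepsilon<|\nabla_e\varphi|\leq1\}}\Big)\ .$$
Expand the product into $3^{|F|}$ terms. In each term, one of the three summands is chosen for at least $|F|/3$ edges, so its expectation is at most $q^{|F|/3}$. Finally, $3^{|F|}q^{|F|/3}=\delta^{|F|}$. $\Box$

\medskip
For $B\subseteq E$, choose one vertex in each connected component of the graph $(X,B)$, taking $o$ in the component of $o$. For $v\in\R^n$, let $v^B$ be the function that is constant on each component and agrees with $v$ at the chosen vertex. Then $v^B\in\R^n$ and $\nabla_ev^B=0$ for all $e\in B$.

\begin{lemma}\label{contract}
For every $v\in\R^n$,
$$\E\,D(v-v^\B)\leq\tfrac14D(v)\qquad\textnormal{and}\qquad\sum_{e\in E}\E\big(\nabla_ev^{\B\setminus\{e\}}\big)^2\leq3D(v)\ .$$
\end{lemma}
Proof. Put $R_o=0$, and for $x\neq o$ put
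$$R_x=\sum_\gamma|\gamma|\sum_{e\in\gamma}(\nabla_ev)^2\ .$$
The outer sum runs over the self-avoiding paths $\gamma\subseteq\B$ that start at $x$ and do not have $o$ as an interior vertex. If $B\subseteq\B$, then $v(x)-v^B(x)$ is either zero or, up to sign, the increment of $v$ along such a path. So $(v(x)-v^B(x))^2\leq R_x$.

A given edge lies on at most $2k\Delta^{k-1}$ oriented paths of length $k$ that do not have $o$ as an interior vertex. By Lemma \ref{rare},
$$2\Delta\sum_x\E R_x\leq4D(v)\sum_{k\geq1}k^2(\delta\Delta)^k\leq\tfrac14D(v)\ .$$
For an edge $e$ with endpoints $x,y$ and any $B\subseteq\B$, we have $(\nabla_e(v-v^B))^2\leq2(R_x+R_y)$, and hence $(\nabla_ev^B)^2\leq2(\nabla_ev)^2+4(R_x+R_y)$. Summing over $e$ gives both assertions. $\Box$

\medskip
\noindent Proof of the lower bound in Theorem \ref{main}:

Fix $\theta\neq0$ and let $v=\G\theta$, so that $D(v)=\theta\cdot\G\theta$. Since $\theta\cdot f$ is the Dirichlet inner product of $v$ and $f$, Lemma \ref{contract} gives
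\begin{equation}\label{signal}
\E(\theta\cdot v^\B)\geq D(v)-\big(D(v)\ \E D(v-v^\B)\big)^{1/2}\geq\tfrac12D(v)\ .
\end{equation}
For $B\subseteq E$, the measure $\Prob(\varphi\in\cdot\,,\ \B=B)$ has density $H_BF_B^2$, where
$$H_B=\frac1Z\prod_{e\in B}(e^{-U_e}-\zeta_e^2)(\nabla_e\varphi)\ ,\qquad F_B=\prod_{e\notin B}\zeta_e(\nabla_e\varphi)\ .$$
Let $\partial$ denote the derivative in the direction $v^B$. If $v^B\neq0$, then along every line in this direction $H_B$ is constant, while $F_B$ is smooth and compactly supported. We may thus integrate by parts:
$$\int(\theta\cdot v^B)H_BF_B^2\,d\varphi=-2\int(\theta\cdot\varphi)H_BF_B\,\partial F_B\,d\varphi\ .$$
If $v^B=0$, both sides vanish. Summing over $B$ and using the Cauchy-Schwarz inequality, we get
\begin{equation}\label{cr}
\big(\E(\theta\cdot v^\B)\big)^2\leq4J\ \E(\theta\cdot\varphi)^2\ ,\qquad J=\sum_B\int H_B(\partial F_B)^2d\varphi\ .
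\end{equation}
A second integration by parts, together with (\ref{zeta}), shows that
\begin{eqnarray*}
2\int H_B(\partial F_B)^2d\varphi&=&\int H_B\big((\partial F_B)^2-F_B\,\partial^2F_B\big)d\varphi\\
&=&\sum_{e\notin B}(\nabla_ev^B)^2\int H_B\,\big((\zeta_e')^2-\zeta_e\zeta_e''\big)(\nabla_e\varphi)\prod_{e'\notin B\cup\{e\}}\zeta_{e'}^2(\nabla_{e'}\varphi)\,d\varphi\\
&\leq&M\sum_{e\notin B}(\nabla_ev^B)^2\ \Prob(\B\setminus\{e\}=B)\ .
\end{eqnarray*}
In the second line, the terms involving derivatives of two different factors have cancelled. Summing over $B$ and applying Lemma \ref{contract}, we obtain $2J\leq3MD(v)$. Inequalities (\ref{signal}) and (\ref{cr}) now yield
$$\E(\theta\cdot\varphi)^2\geq\frac{D(v)}{24M}=\frac{\theta\cdot\G\theta}{24M}\ .$$
Since $\E\varphi=0$, this completes the proof. $\Box$

\end{document}
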